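\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[subsection]{Remark}
\numberwithin{equation}{section}
\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\CC}{\mathbb C}\nc{\PP}{\mathbb P}\nc{\BS}{\mathbb S}
\nc{\CA}{\mathcal A}\nc{\CH}{\mathcal H}\nc{\CM}{\mathcal M}\nc{\CN}{\mathcal N}
\nc{\CO}{\mathcal O}\nc{\CQ}{\mathcal Q}\nc{\CS}{\mathcal S}\nc{\CW}{\mathcal W}
\nc{\CX}{\mathcal X}\nc{\CY}{\mathcal Y}\nc{\QM}{\mathcal{QM}}
\nc{\bD}{\mathbf D}\nc{\bR}{\mathbf R}\nc{\bW}{\mathbf W}
\nc{\cG}{\check G}\nc{\cL}{\check L}
\nc{\cg}{\check{\mathfrak g}}\nc{\cl}{\check{\mathfrak l}}\nc{\cu}{\check{\mathfrak u}}
\nc{\fm}{\mathfrak m}\nc{\ft}{\mathfrak t}\nc{\fz}{\mathfrak z}
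\nc{\eps}{\varepsilon}\nc{\la}{\langle}\nc{\ra}{\rangle}
\nc{\Hom}{\on{Hom}}\nc{\Ext}{\on{Ext}}\nc{\IH}{\on{IH}}\nc{\IC}{\on{IC}}
\nc{\Gr}{\on{Gr}}\nc{\Bun}{\on{Bun}}\nc{\BunP}{\overline{\on{Bun}}_P}
\nc{\ch}{\on{ch}}\nc{\ev}{\on{ev}}\nc{\Ad}{\on{Ad}}

\begin{document}
\title[The finite AGT relation on the projective line]{The finite AGT relation on the projective line: quasimaps' spaces and semiregular bimodules over finite $W$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Braverman, Feigin, Finkelberg and Rybnikov identified the localized equivariant intersection cohomology of the spaces of based quasi-maps to a partial flag variety of type $A$ with the universal Verma module over a finite $W$-algebra. We remove the base point, the localization and the restriction on the type.

For every semisimple $G$ and every parabolic subgroup $P$, we prove that the equivariant intersection cohomology of the projective spaces of all quasi-maps from $\PP^1$ to $G/P$ is the semiregular bimodule over the corresponding finite $W$-algebra. The left and right actions come from the points $0$ and $\infty$, and each is the commutant of the other. Twisting the target by $G$-bundles corresponds to applying translation functors. The Verma module and its Whittaker vector are recovered from an open subset.
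\end{abstract}
\maketitle

\section{Introduction}

\subsection{The setup}
Fix a semisimple simply connected complex group $G$, a parabolic subgroup $P$ with Levi factor $L$, and a maximal torus $T\subset L$. Langlands dual objects carry a check. The lattice $\Lambda=H_2(G/P,\mathbb Z)$ is the character lattice of the torus $Z(\cL)$. The simple coroots that do not belong to $L$ give a basis of $\Lambda$. We write $\theta\ge0$ if the coordinates of $\theta$ are non-negative, and we call their sum $|\theta|$ the \emph{height} of $\theta$. Put $\ell(\theta)=\la\theta,c_1(G/P)\ra$.

For $\theta\geq0$ let $\CQ^\theta$ be Drinfeld's space of quasi-maps of degree $\theta$ from $\PP^1$ to $G/P$. It is a projective variety of dimension $\dim G/P+\ell(\theta)$, usually singular. A point of it is a map of some degree $\theta'\le\theta$ together with an effective $\Lambda$-valued divisor of degree $\theta-\theta'$, called the \emph{defect}. The quasi-maps that have no defect at $\infty$ and send $\infty$ to the base point form the affine variety $\QM^\theta$ of \emph{based} quasi-maps. Thus $G\times_P\QM^\theta$ is open in $\CQ^\theta$.

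We also allow the target to be twisted. Let $\lambda$ be a dominant coweight. A point of the Schubert variety $\overline{\Gr}{}^\lambda$ in the affine Grassmannian is a $G$-bundle $\mathcal F$ on $\PP^1$ trivialized away from $0$. For $\theta\in\Lambda$ let $\CQ^\theta_\lambda$ be the projective variety of pairs consisting of such a point and a quasi-section of $\mathcal F/P$ of degree $\theta$. We have $\CQ_0^\theta=\CQ^\theta$, and every $G$-bundle on $\PP^1$ occurs for some $\lambda$.

\subsection{Equivariant cohomology}
Let $\CC^*$ rotate $\PP^1$, and let $\hbar$ be its weight on the tangent line at $\infty$. Set
$$
\CH_\lambda=\bigoplus_{\theta\in\Lambda}\IH^*_{G\times\CC^*}(\CQ_\lambda^\theta),\qquad \CH=\CH_0 .
$$
These spaces are bigraded: a class in $\IH^j_{G\times\CC^*}(\CQ^\theta_\lambda)$ has \emph{weight} $\theta$ and \emph{degree} $j-\dim\CQ^\theta_\lambda+\dim G/P$. The automorphism $z\mapsto z^{-1}$ of $\PP^1$ induces an involution $\iota$ of $\CH$. It changes the sign of $\hbar$. Modulo $\hbar$ it is the identity, because $PGL(2)$ is connected.

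\subsection{The main theorem}
Let $e$ be a principal nilpotent element of $\cl$. Let $\CW$ be the finite $W$-algebra of $(\cg,e)$, in its graded form over $\CC[\hbar]$. It quantizes the Slodowy slice $\CS$ at $e$. The finite AGT conjecture of \cite{BFFR} says that $\bigoplus_\theta\IH^*_{L\times\CC^*}(\QM^\theta)$ becomes the universal Verma module over $\CW$ once the equivariant parameters are inverted. The main theorem of \cite{BFFR} proves this in type $A$.

We determine the cohomology of the whole of $\CQ^\theta_\lambda$. Write $\cg=\cu_-\oplus\cl\oplus\cu$, put $\CS_-=\CS\cap(\cu_-\oplus\cl)$, and let $d=\dim\cu^e$ be the codimension of $\CS_-$ in $\CS$. For a $\CW$-module $E$, let $\Gamma(E)$ consist of the vectors killed by all elements of $\CW$ of sufficiently negative height. We define the \emph{semiregular bimodule} by
$$
\BS=R^d\Gamma(\CW),
$$
with the bigrading shifted as in Section \ref{SS:semi}. It quantizes the local cohomology $H^d_{\CS_-}(\CS,\CO)$, and it is modelled on the semiregular bimodule of an enveloping algebra \cite{Ar,So}. For a representation $V$ of $\cG$, let $T_V$ be the $\CW$-bimodule of translation by $V$ (Section \ref{SS:eqW}). Let $V_\lambda$ be the irreducible representation with highest weight $\lambda$.

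\begin{Thm}\label{T:main}
Let $G$ and $P$ be arbitrary. Hecke modifications at $0\in\PP^1$ give an action of $\CW$ on every $\CH_\lambda$, with the following properties.
\begin{enumerate}
\item There is an isomorphism of bigraded $\CW$-modules $\CH\simeq\BS$. It is unique up to a scalar.
\item The operators at $\infty$ give the right action on $\BS$. More precisely, $\iota w\iota(s)=s\,\tau(w)$, where $\tau$ is an anti-automorphism of $\CW$ with $\tau(\hbar)=-\hbar$ and $\tau\equiv\on{id}\bmod\hbar$. Every homogeneous endomorphism of the $\CW$-module $\CH$ has this form.
\item For every $\lambda$ there is an isomorphism of bimodules $\CH_\lambda\simeq T_{V_\lambda}\otimes_\CW\BS$. The right action on $\CH_\lambda$ again comes from $\infty$.
\item The compactly supported cohomology of the open subsets $G\times_P\QM^\theta$ is a submodule of $\CH$, isomorphic to the universal Verma module.
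\end{enumerate}
\end{Thm}

Let $\CN\subset\cg$ be the nilpotent cone. Forgetting the equivariance gives the following statement.

\begin{Cor}\label{C:main}
There is an isomorphism of bigraded $\CC[\CS\cap\CN]$-modules
$$
\bigoplus_\theta\IH^*(\CQ^\theta_\lambda)\simeq V_\lambda\otimes H^d_{\CS_-\cap\CN}(\CS\cap\CN,\CO).
$$
\end{Cor}

For example, if $G=SL(n)$ and $G/P=\PP^{n-1}$, then $\CQ^k=\PP^{nk+n-1}$ and $\CS\cap\CN$ is the surface $XY=H^n$. Its first cohomology with support in $Y=0$ has the basis $H^jY^{-k-1}$, where $k\geq0$ and $0\le j<n(k+1)$.

\subsection{Earlier work}
The based spaces were treated for a Borel subgroup in \cite{B}, and for type $A$ in \cite{BFFR} and \cite{N}. Versions for Coulomb branches of gauge theories appear in \cite{HKW,BT}. Here the based statement comes out as a by-product (Theorem \ref{T:based}).

For a Borel subgroup, an action of $\cg$ on $\bigoplus\IH^*(\CQ^\theta)$ was constructed in \cite{FK,FFKM}. Those papers conjecture that this module is a local cohomology group of $\CN$ (see \cite[7.5]{FFKM}), and that conjecture suggested Theorem \ref{T:main}. In type $A$, operators of Yangian type on the cohomology of Quot and hyperquot schemes of curves were constructed in \cite{MN,Ka}. Shen \cite{Sh} obtained tilting $\mathfrak{gl}(n)$-modules from relative quasi-maps by combining a Bia\l ynicki-Birula filtration with Poincar\'e duality. We use the same principle in Section \ref{S:proof}.

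For general $G$ and $P$ we have neither a Yangian presentation of $\CW$ nor a small resolution of $\CQ^\theta$ at our disposal. We construct the action from the derived Satake equivalence \cite{BF} and from the Hecke morphisms of lowest possible degree. The latter are a variant of the Drinfeld--Pl\"ucker structures of \cite{Ga}. The algebra $\bR$ in which they are multiplied is of the kind used in \cite{ABG}.

\subsection{Organization of the paper}
Section \ref{S:W} characterizes $\BS$ as a tilting module. Section \ref{S:eq} describes the equivariant $W$-algebra by generators and relations. Section \ref{S:hecke} uses this description to construct the action, and Section \ref{S:proof} proves Theorem \ref{T:main}. In Section \ref{S:based} we return to based quasi-maps.

\section{Finite $W$-algebras and the semiregular bimodule}\label{S:W}

\subsection{$W$-algebra}
Let $(e,h,f)$ be a principal $\mathfrak{sl}_2$-triple of $\cl$, where $h$ is the sum of the positive roots of $L$. For a finite-dimensional $\cG$-module $V$, let $V(i)$ be the eigenspaces of $h$, let $m(V)$ be its largest eigenvalue, and let $V_\theta$ be the weight spaces of $Z(\cL)$. We identify $\cg$ with $\cg^*$ by the Killing form.

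Let $U$ be the $\CC[\hbar]$-algebra generated by $\cg$ with the relations $xy-yx=\hbar[x,y]$. Let $N\subset\cG$ be the unipotent group with Lie algebra $\cg(\le-1)$. Put
$$
\fm_e=\{x-(e,x):\ x\in\cg(\le-2)\},\qquad \CW=(U/U\fm_e)^N .
$$
We give $\hbar$ degree $2$ and $\cg(i)$ degree $i+2$. Weights are taken with respect to $Z(\cL)$. By \cite{GG}, the action map $N\times\CS\to e+\cg(\le1)$ is an isomorphism, $\CW$ is free over $\CC[\hbar]$, and $\CW/\hbar\CW=\CC[\CS]$. At $\hbar=1$ one gets the usual algebra $U(\cg,e)$.

All modules below are bigraded, and $\Hom$ and $\Ext$ are summed over all shifts. In a character $\ch$, the variable $t$ records the degree and $q$ records the weight.

Lift homogeneous bases of the centralizers $\cu^e$, $\cl^e$, $\cu_-^e$ to homogeneous generators $X_j$, $H_k$, $Y_j$ of $\CW$. We number them so that $X_j$ and $Y_j$ have the same degree $d_j\geq2$ and have weights $\beta_j$ and $-\beta_j$, for $1\le j\le d$. The ordered monomials $X^aH^bY^c$ form a $\CC[\hbar]$-basis of $\CW$. Define polynomials $P_\theta$ by
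$$
\sum_\theta P_\theta(t)q^\theta=\prod_{j=1}^d(1-t^{d_j}q^{\beta_j})^{-1}.
$$

\subsection{Verma modules}
Subscripts such as $\CW_{<0}$ refer to the height. The universal left and right Verma modules are
$$
M=\CW/\CW\CW_{<0},\qquad M'=\CW/\CW_{>0}\CW .
$$
Thus $M$ is a lowest weight module, as in \cite{B}. An automorphism of $\cg$ that fixes the triple and inverts $Z(\cL)$ converts this to the convention of \cite{BFFR}. We use the following results of \cite[Sections 3--5]{BGK}, written in graded form.

The monomials $X^aH^b$ and $H^bY^c$ form $\CC[\hbar]$-bases of $M$ and $M'$. The weight zero components of $M$ and $M'$ are one and the same quotient algebra $A$ of the weight zero part of $\CW$. It acts on $M$ from the right and on $M'$ from the left. There is an identification
$$
A=\CC[\ft]^{W_L}[\hbar]
$$
under which the map from the center $Z=U^{\cG}$ to $A$ is the Harish-Chandra isomorphism onto $\CC[\ft]^{W_G}[\hbar]$. Here $W_L$ and $W_G$ are the Weyl groups. Finally, each $\zeta\in\fz:=\on{Lie}Z(\cL)\subset\ft^*$ lifts to an element $\hat\zeta\in\CW$ such that $[\hat\zeta,w]=\hbar\la\theta,\zeta\ra w$ for $w$ of weight $\theta$.

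Call a non-zero vector \emph{singular} if $\CW_{<0}$ kills it. Suppose that the specialization of $M$ at a point $(a,\hbar)$, over an algebraically closed field, has a singular vector of weight $\theta$. We may take it to be an eigenvector for the left action of $A$. Comparing the actions of $Z$ and of $\hat\zeta$, we find $\sigma\in W_G$ with
\begin{equation}\label{E:link}
\zeta(\sigma a)=\zeta(a)+\hbar\la\theta,\zeta\ra\qquad\text{for all }\zeta\in\fz .
\end{equation}
At the generic point this forces $\theta=0$. Hence all singular vectors of $M$ have weight zero.

\begin{Lem}\label{L:verma}
Let $E$ be a $\CW$-module whose weight spaces are free over $Z$. Suppose that $\ch E=c\cdot\ch M$, where $c$ is a Laurent polynomial all of whose weights have the same height. Then $E$ is a direct sum of shifts of $M$. The same holds for right modules and $M'$.
\end{Lem}

\begin{proof}
The part $E_0$ of lowest height is an $A$-module. It is free of finite rank over $Z$, so it is a maximal Cohen--Macaulay module over the polynomial ring $A$. Hence it is free over $A$. The map $M\otimes_AE_0\to E$ is injective, since a non-zero kernel would contain a singular vector outside $E_0$. The characters of the two sides agree. The proof for right modules is symmetric.
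\end{proof}

\begin{Lem}\label{L:J}
The left ideal $J_k=\CW\CW_{\le-k}$ is spanned over $\CC[\hbar]$ by the monomials $X^aH^bY^c$ in which $Y^c$ has height at most $-k$. Consequently $J_k/J_{k+1}$ is a sum of shifts of $M$, generated by the $Y^c$ of height $-k$.
\end{Lem}

\begin{proof}
Let $M_j$ be the part of $M$ of height $j$. The monomials $Y^c$ of height $-j$ define $A$-linear maps $M_j\to A$. They have no common kernel, because every non-zero submodule of $M$ contains a singular vector. Their number is the rank of $M_j$, so they are linearly independent over $A$.

The listed monomials lie in $J_k$. Let $w$ be a non-zero combination of the others, and let $-j>-k$ be the largest height of a factor $Y^c$ that occurs in $w$. By the independence just proved, $wM_j\ne0$. But $J_kM_j=0$, so $w\notin J_k$.
\end{proof}

\subsection{The semiregular bimodule}\label{SS:semi}
The functor $\Gamma$ takes $\CW$-modules to $\CW$-modules, and
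$$
R^i\Gamma(E)=\varinjlim\Ext^i(\CW/J_k,E).
$$
The right action on $\BS=R^d\Gamma(\CW)$ comes from functoriality. The subvariety $\CS_-$ is given by $Y_1=\dots=Y_d=0$. So $H^d_{\CS_-}(\CS,\CO)$ has the basis $X^aH^bY^{-c}(Y_1\cdots Y_d)^{-1}$. We shift the bigradings so that $(Y_1\cdots Y_d)^{-1}$ has degree and weight zero.

By a \emph{Verma flag} we mean an exhaustive increasing filtration, indexed by the non-negative integers, whose successive quotients are sums of shifts of $M$ (of $M'$, for right modules).

\begin{Prop}\label{P:S}
\begin{enumerate}
\item $\BS$ has no $\hbar$-torsion, and $\BS/\hbar\BS=H^d_{\CS_-}(\CS,\CO)$ as a bimodule. Moreover,
\begin{equation}\label{E:chS}
\ch\BS=\ch M\cdot\sum_\gamma P_\gamma(t^{-1})q^\gamma .
\end{equation}
\item $\BS$ has a Verma flag that begins with $M$, and $\Ext^1(M,\BS)=0$.
\item Every homogeneous endomorphism of the left module $\BS$ is right multiplication by a unique element of $\CW$.
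\end{enumerate}
\end{Prop}

\begin{proof}
(1) The space $\Ext^i_\CW(M,\CW/\hbar)=\Ext^i_{\CC[\CS]}(\CC[\CS_-],\CC[\CS])$ vanishes for $i\ne d$. By the graded Nakayama lemma, $\Ext^i(M,\CW)=0$ for $i\neq d$. The long exact sequence then shows that $\Ext^d(M,\CW)$ has no $\hbar$-torsion and, after our shift, has character $\ch M$. Lemma \ref{L:J} now gives $R^i\Gamma(\CW)=0$ for $i\ne d$, the absence of torsion, and \eqref{E:chS}.

The modules $\CW/J_k$ are flat over $\CC[\hbar]$, and the ideals $J_k$ modulo $\hbar$ are cofinal with the powers of $(Y_1,\dots,Y_d)$. So injective $\CC[\CS]$-modules are $\Gamma$-acyclic, and $R\Gamma(\CW/\hbar)$ is the usual local cohomology. This identifies $\BS/\hbar\BS$.

(2) Lift $Y^{-c}(Y_1\cdots Y_d)^{-1}$ to a homogeneous $s_c\in\BS$. By \eqref{E:chS} the degrees in each weight space are bounded below, so the elements $X^aH^bs_c$ form a $\CC[\hbar]$-basis. Let $\BS_k$ be the span of those for which $s_c$ has height at most $k$. It contains all vectors of height at most $k$. Hence the $s_c$ of height $k+1$ are singular modulo $\BS_k$. By induction the $\BS_k$ are submodules and form a Verma flag.

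Let $\mathcal C$ be the category of modules with $\Gamma(E)=E$, that is, of modules in which the heights in every cyclic submodule are bounded below. It is closed under extensions, because $\CW$ is Noetherian. The functor $\Gamma$ is right adjoint to the inclusion of $\mathcal C$, so it takes injective modules to injective objects of $\mathcal C$. Therefore $\Ext^i_{\mathcal C}(M,\BS)=\Ext^{d+i}(M,\CW)$. This gives $\Ext^1(M,\BS)=0$ and $\ch\Hom(M,\BS)=\ch M$.

(3) The Verma flag gives the coefficientwise inequality
$$
\ch\Hom(\BS,\BS)\le\ch M\cdot\ch\CC[Y_1,\dots,Y_d]=\ch\CW .
$$
The right action of $\CW$ is faithful, since it is faithful modulo $\hbar$.
\end{proof}

The next statement is the standard uniqueness argument for tilting modules, cf.\ \cite{So}.

\begin{Prop}\label{P:rec}
Let $E$ be a $\CW$-module with $\ch E=\ch\BS$, whose weight spaces are free over $Z$. Suppose that $E$ has a Verma flag beginning with $M$, and that the right module $E^\vee=\Hom_Z(E,Z)$ has a Verma flag. Then $E\simeq\BS$.
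\end{Prop}

\begin{proof}
Modulo $\hbar$, the complex $M'\otimes^L_\CW M$ is $\CC[H,Y]\otimes^L_{\CC[X,H,Y]}\CC[X,H]=\CC[H]$. By Nakayama's lemma $M'\otimes^L_\CW M=A$, which is free over $Z$. So $E^\vee\otimes^L_\CW M$ is a free $Z$-module in cohomological degree zero. Its $Z$-dual is $R\Hom(M,E)$, whence $\Ext^1(M,E)=0$.

We can now extend the identity of $M$ along the two Verma flags, to get maps $\BS\to E$ and $E\to\BS$ of bidegree zero. By Proposition \ref{P:S}(3) their composition $\BS\to\BS$ is the identity. Since the characters agree, both maps are isomorphisms.
\end{proof}

\section{Generators and relations for the equivariant $W$-algebra}\label{S:eq}

\subsection{The equivariant $W$-algebra}\label{SS:eqW}
Let $\bD$ be the algebra of $\hbar$-differential operators on $\cG$. We identify $U$ with the left invariant operators. For $x\in\cg$ let $\mu(x)$ be $\hbar$ times the right invariant vector field with value $x$ at $1$. Then $\mu$ extends to an anti-homomorphism $U\to\bD$, and
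\begin{equation}\label{E:mom}
[r,\mu(x)]=\hbar\,x(r)\qquad(r\in\bD),
\end{equation}
where $\cG$ acts by left translations. We let $N$, $Z(\cL)$ and $h$ act by right translations. The degree of a function is its $h$-eigenvalue, and $\deg\mu(x)=2$. This extends the bigrading of $U$. The equivariant $W$-algebra (cf.\ \cite{Lo}) is
$$
\bW=(\bD/\bD\fm_e)^N .
$$
We have $\bW^{\cG}=\CW$. The translation bimodules (cf.\ \cite{Go}) are $T_V=(V\otimes\bW)^{\cG}$.

We compare $\bW$ with the simpler algebra $\bD^N$. Put
$$
\CA=\CC[\cG/N]=\bigoplus_{V\text{ irreducible}}V\otimes V(m(V))^* ,
$$
where $v\otimes\xi$ is the function $g\mapsto\la g\xi,v\ra$. It has degree $-m(V)$. Multiplication $a\otimes u\mapsto a\mu(u)$ identifies $\CA\otimes U$ with $\bD^N$. So $\bD^N$ is generated over $\CC[\hbar]$ by the algebra $\CA$ and the space $\mu(\cg)$, subject only to \eqref{E:mom}. Modulo $\hbar$ it is the algebra of functions on $\cG/N\times\cg$.

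Fix a point $e'\in e+\cg(\le1)$, and let $\ev:\bD^N\to\CC$ be evaluation at $(1,e')$. Consider an irreducible $\cG$-submodule of $\bD^N$ that is bihomogeneous and isomorphic to $V$. We call it \emph{negligible} if its degree is at most $-m(V)$ and $\ev$ vanishes on it.

\begin{Thm}\label{T:pres}
The homomorphism $\bD^N\to\bW$ is surjective. Its kernel is the two-sided ideal $I$ generated by the negligible submodules. Moreover, $\bW/\hbar\bW=\CC[\cG\times\CS]$.
\end{Thm}

\begin{proof}
\emph{Step 1.} Choose an irreducible $V$, with $m=m(V)$, such that $V(m)^*$ is a line $\CC\xi$ whose stabilizer is the parabolic subgroup with unipotent radical $N$. Let $\CA_1=V\otimes\xi\subset\CA$. The open subsets $\{a\ne0\}$ of $\cG/N$, for $a\in\CA_1$, are affine and cover $\cG/N$. By $\mathfrak{sl}_2$-theory there is $v\in V(-m)$ with $\la\xi,e^mv\ra=1$. Consider the function
$$
y(g,x)=\la g\xi,\,x^mgv\ra
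$$
on $\cG/N\times\cg$. It is $\cG$-invariant, has degree and weight zero, and lies in the ideal generated by $\CA_1$. It equals $1$ on the closed subvariety
$$
\CX=\cG\times_N(e+\cg(\le1))\simeq\cG\times\CS,
$$
because for $x\in e+\cg(\le1)$ only the term $e^m$ of $x^m$ takes $V(-m)$ to $V(m)$.

\emph{Step 2: surjectivity.} The closed subscheme $\{y=1\}$ of $\on{Spec}\CA\times\cg$ lies in the open subset $\cG/N\times\cg$. Hence $\CX$ is closed in $\on{Spec}\CA\times\cg$, and $\bD^N\to\CC[\CX]$ is onto. This map factors through the injection $\bW/\hbar\bW\to\CC[\CX]$, which is therefore bijective. The degrees in each isotypic component of $\bW$ are bounded below, so $\bD^N\to\bW$ is onto.

The $V$-isotypic part of $\CC[\cG\times\CS]$ begins in degree $-m(V)$, for any irreducible $V$, and in that degree it lies in $\CA$. So the same is true of $\bW$. The map $\ev$ factors through $\bW$, and a $\cG$-stable space of functions that vanish at $1$ is zero. Thus $I$ maps to zero in $\bW$.

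\emph{Step 3: the space $\CM=(\CC[\cG]\fm_e)^N$ lies in $I$.} It is bigraded and is killed by $\ev$. Its multiplicity space for an irreducible $V$ is $(V^*\otimes\fm_e)^N$. Take a non-zero homogeneous element of this space, and consider its component with the lowest $h$-eigenvalue in the first factor. This component lies in $(V^*)^N\otimes\fm_e$. Now $(V^*)^N$ has degree $-m(V)$, and the degrees in $\fm_e$ are non-positive. So $\CM$ is a sum of negligible submodules.

\emph{Step 4: the kernel lies in $I$.} Regard $s\in\bD^N=\CA\otimes U$ as a $U$-valued function on $\cG/N$. It lies in the kernel exactly when $s(g)\in U\cdot\Ad_g\fm_e$ for all $g$. It lies in $\CM$ exactly when $s(g)\in\Ad_g\fm_e$ for all $g$. Right multiplication by $\mu(u)$ replaces $s(g)$ with $us(g)$.

Let $s$ be in the kernel and let $a\in\CA_1$. On the affine open set $\{a\neq0\}$ a surjection of vector bundles is surjective on sections. Therefore $a^ks\in\CM\mu(U)\subset I$ for large $k$. It follows that $\CA_1^ks\subset I$ for large $k$.

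Apply Step 1 to the $k$-th Cartan power of $V$. The resulting function lifts to an invariant element $y_k\in\bD^N\CA_1^k$ of bidegree zero. The line spanned by $y_k-1$ is zero or negligible. Hence $s\equiv y_ks\equiv0$ modulo $I$.
\end{proof}

\section{Drinfeld's compactification and Hecke functors}\label{S:hecke}

\subsection{The sheaf $F$}
Let $\BunP$ be Drinfeld's compactification of the stack of $P$-bundles on $\PP^1$, in the version attached to $[P,P]$; see \cite{BG,BFGM}. Its components are indexed by $\eta\in\Lambda$, and are irreducible of dimension $\ell(\eta)-\dim P$. The open substack where the $G$-bundle is trivial is $\bigsqcup_\eta G\backslash\CQ^\eta$.

Let $\CY\supset\BunP$ be the ind-stack in which the defect at $0$ may be any element of $\Lambda$. Adding $\theta\cdot0$ to the defect is an automorphism $t_\theta$ of $\CY$. Let $F$ be the intersection complex of $\BunP$, shifted so that it is the constant sheaf in degree zero on $\Bun_P$. Put $F_\theta=t_{\theta*}F$. Unless stated otherwise, morphisms are taken in the $\CC^*$-equivariant derived category.

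We use the computation of \cite[Section 7]{BFGM}. On the locus with a fixed defect $\sum_x\gamma_x\cdot x$, the complex $F$ has constant cohomology sheaves, and its stalks have Poincar\'e polynomial
\begin{equation}\label{E:stalk}
\prod_x t^{\ell(\gamma_x)}P_{\gamma_x}(t^{-1}).
\end{equation}
Suppose that the root $-\alpha$ of $\cg$ occurs in the vector of $\cu_-^e$ lifted by $Y_j$. Then $d_j=2-\alpha(h)$, and so
\begin{equation}\label{E:dj}
\ell(\beta_j)-d_j=2\on{ht}(\alpha)-2 ,
\end{equation}
where $\on{ht}$ is the usual height of a root. In particular, only even powers of $t$ occur in \eqref{E:stalk}.

\subsection{The Satake equivalence}\label{SS:sat}
Let $\IC_V$ be the perverse sheaf on $\Gr$ attached to a representation $V$, and let $\mathbf 1$ be the unit object. Let $\Sigma_\theta\subset\Gr$ be the union of the semi-infinite orbits whose coweights project to $\theta\in\Lambda$. The union $\Sigma_{\le\theta}$ of the $\Sigma_{\theta'}$ with $\theta'\le\theta$ is closed. By \cite{MV},
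$$
H^*(\Gr,\IC_V)=V,\qquad H^*_c(\Sigma_\theta,\IC_V)=V_\theta,\qquad H^*(\Sigma_{\le\theta},\IC_V)=\bigoplus_{\theta'\le\theta}V_{\theta'},
$$
and the natural maps between these spaces are the evident ones. The space $V_\theta(i)$ sits in degree $\ell(\theta)+i$, which is even. The tensor structure on $H^*(\Gr,-)$ is defined by fusion.

By \cite[Theorems 2 and 5]{BF}, the Satake functor extends to a full monoidal embedding of the free Harish-Chandra bimodules $U\otimes V$ into the $G[[z]]\rtimes\CC^*$-equivariant derived category of $\Gr$. Under this embedding, equivariant cohomology is Kostant--Whittaker reduction. We need this in the following form. There is a morphism $\mu:\IC_{\cg}\to\mathbf 1[2]$ with these properties.
\begin{enumerate}
\item[(a)] The difference $\on{id}_V\star\mu-\mu\star\on{id}_V$ is $\hbar$ times the action map $\cg\otimes V\to V$.
\item[(b)] The morphism $\mu$ identifies $U^{op}$ with $\bigoplus_VV\otimes\Ext^*(\IC_V,\mathbf 1)$. On invariants this is the Harish-Chandra isomorphism $Z\simeq H^*_{G\times\CC^*}(pt)$, possibly composed with $a\mapsto-a$. (The sign is determined in Section \ref{S:based}.)
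\item[(c)] On non-equivariant cohomology, $\on{id}_V\star\mu$ induces the map $v\otimes x\mapsto(e',x)v$, where $e'$ is a principal nilpotent element of $\cg$.
\end{enumerate}
For degree reasons $e'$ is a sum of simple root vectors. We take $e$ to be its component in $\cl$. Then $e'\in e+\cg(\le0)$, and we use this point to define $\ev$.

\subsection{Hecke functors}
The derived Satake category acts on complexes on $\CY$ by modifying the $G$-bundle at $0$. This action commutes with the $t_\theta$. We write $V*K$ for the action of $\IC_V$ on $K$.

Let $p\in\CY$ have defect $D$, and trivialize its $P$-bundle near $0$. The modifications of $p$ are then parametrized by $\Gr$. Those in $\Sigma_\theta$ have defect $D-\theta\cdot0$, and
$$
(V*K)_p=H^*(\Gr,\IC_V\otimes K|_{\Gr}).
$$
Let $b:V*F\to F_\theta[k]$ be a morphism, and take $p\in t_\theta\Bun_P$. The canonical map from the constant sheaf to $F$ gives a functional
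$$
\eps(b):\ V=H^*(\Gr,\IC_V)\longrightarrow(V*F)_p\xrightarrow{\ b\ }\CC .
$$
It depends only on the connected component of $\CY$ that contains $p$.

\begin{Prop}\label{P:min}
Let $m=m(V)$, and restrict to one connected component of $\CY$. If $k+\ell(\theta)<-m$, then $\Hom(V*F,F_\theta[k])=0$. If $k+\ell(\theta)=-m$, then $\eps$ is a bijection from $\Hom(V*F,F_\theta[k])$ onto $V_\theta(m)^*$.
\end{Prop}

\begin{proof}
Filter $\Gr$ by the $\Sigma_{\theta'}$. The complex $F$ has constant cohomology sheaves on each $\Sigma_{\theta'}$, and all degrees are even. So the stalk $(V*F)_p$ is filtered with graded pieces $V_{\theta'}\otimes(F_{\theta'})_p$. Thus $V*F$ has the same stalk dimensions as $\bigoplus_{\theta'}V_{\theta'}\otimes F_{\theta'}$.

Let $n$ be the dimension of our component of $\BunP$. Then $F_{\theta'}[n-\ell(\theta')]$ is perverse, and $V_{\theta'}$ lives in degrees at most $\ell(\theta')+m$. Hence $V*F$ lies in perverse degrees at most $n+m$. This proves the vanishing.

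In the critical degree a morphism is a map of perverse sheaves
$$
{}^pH^{n+m}(V*F)\to F_\theta[n-\ell(\theta)],
$$
so the equivariance plays no role. The complex $V*F$ is a proper direct image of intersection complexes. By the decomposition theorem, the source of this map is a direct sum of intersection complexes. Therefore the map is the same as a morphism from the cohomology sheaf of $V*F$ in degree $\ell(\theta)+m$ to the constant sheaf, over a small dense open part of $t_\theta\Bun_P$.

At $p\in t_\theta\Bun_P$, the pieces with $\theta'<\theta$ lie in smaller degrees by \eqref{E:stalk}. So this cohomology sheaf has stalk $H_c^{\ell(\theta)+m}(\Sigma_\theta,\IC_V)=V_\theta(m)$. It is constant, because $P[[z]]$ is connected. Finally, the map $V\to(V*F)_p$ factors through $H^*(\Sigma_{\le\theta},\IC_V)$. In degree $\ell(\theta)+m$ it is therefore the projection onto $V_\theta(m)$.
\end{proof}

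For $\xi\in V_\theta(m)^*$, let $b_\xi$ be the morphism with $\eps(b_\xi)=\xi$ on every component. The same construction at another point $x\in\PP^1$ gives morphisms $b^x_\xi$, which are equivariant if $x=\infty$. Proposition \ref{P:min} and its proof also apply to modifications at two distinct points. One replaces $\Gr$ by $\Gr\times\Gr$, the representation $V$ by $V\boxtimes V'$, and $\theta$ by a pair $(\theta,\theta')$.

\begin{Lem}\label{L:prod}
Let $\xi\in V_\theta(m)^*$ and $\xi'\in V'_{\theta'}(m')^*$, where $m=m(V)$ and $m'=m(V')$. For $x\in\PP^1$ let $c_x$ be the following composition, with shifts omitted:
$$
V*(V'*_xF)\xrightarrow{\ V*b^x_{\xi'}\ }V*F_{\theta'\cdot x}\xrightarrow{\ b_\xi\ }F_{\theta\cdot0+\theta'\cdot x}.
$$
Then $\eps(c_x)=\xi\otimes\xi'$ for all $x$, including $x=0$.
\end{Lem}

\begin{proof}
We may forget the equivariance. Let $x\ne0$. By the two-point version of Proposition \ref{P:min}, the functional $\eps(c_x)$ is supported on $V_\theta(m)\otimes V'_{\theta'}(m')$. This is the compactly supported cohomology of $\Sigma_\theta\times\Sigma_{\theta'}$ in the top degree, and we integrate over the second factor first. The points of $\Sigma_\theta$ have defect exactly $\theta'\cdot x$. On this locus the top cohomology sheaf of $V'*_xF$ is the constant sheaf $V'_{\theta'}(m')$, and $b^x_{\xi'}$ acts on it by $\xi'$. What remains is the action of $b_\xi$ on the top cohomology of $\Sigma_\theta$, which is $\xi$.

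Translations of $\mathbb A^1$ put the $b^x_{\xi'}$, and hence the $c_x$, into one family over $\mathbb A^1$. Fix a $P$-bundle trivialized over $\mathbb A^1$, and restrict this family to the section obtained by adding the defect $\theta\cdot0+\theta'\cdot x$. The cohomology groups of the fibers of the convolution Grassmannian form the constant local system $V\otimes V'$ on $\mathbb A^1$; this is the definition of the tensor structure by fusion. The functionals $\eps(c_x)$ form a morphism from this local system to $\CC$. So they do not depend on $x$.
\end{proof}

\subsection{The action}
Define a rational $\cG$-module $\bR$ by
$$
\Hom_{\cG}(V,\bR)=\bigoplus_{\theta,k}\Hom(V*F,F_\theta[k]).
$$
The summand indexed by $(\theta,k)$ has weight $-\theta$ and degree $k+\ell(\theta)$. The rule $b\cdot b'=b\circ(V*b')$, with the translations understood, makes $\bR$ a bigraded algebra on which $\cG$ acts. By adjunction,
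\begin{equation}\label{E:hom}
\bigoplus_{\theta,k}\Hom(V*F,V'*F_\theta[k])=(\Hom(V,V')\otimes\bR)^{\cG},
\end{equation}
compatibly with composition.

\begin{Thm}\label{T:act}
The morphisms $b_\xi$ and $\mu*F$ define a $\cG$-equivariant homomorphism of bigraded algebras $\rho:\bW\to\bR$.
\end{Thm}

\begin{proof}
By Lemma \ref{L:prod} for $x=0$ and Proposition \ref{P:min}, we have $b_\xi\cdot b_{\xi'}=b_{\xi\otimes\xi'}$. So $v\otimes\xi\mapsto b_\xi(v)$ is a homomorphism $\CA\to\bR$. The morphism $\mu*F$ gives a map $\cg\to\bR$, which satisfies \eqref{E:mom} by \ref{SS:sat}(a). Together they define $\rho:\bD^N\to\bR$.

On each component of $\CY$ we may view $\eps$ as a functional on $\bR$ that kills $\hbar\bR$. By \ref{SS:sat}(c),
$$
\eps\rho\bigl(a\,\mu(x_1)\cdots\mu(x_k)\bigr)=a(1)\,(e',x_1)\cdots(e',x_k).
$$
That is, $\eps\rho=\ev$. So the restriction of $\rho$ to a negligible submodule is a morphism $b:V*F\to F_\theta[k]$ with $k+\ell(\theta)\le-m(V)$ and $\eps(b)=0$. It vanishes by Proposition \ref{P:min}. Now apply Theorem \ref{T:pres}.
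\end{proof}

In particular, $\CW=\bW^{\cG}$ acts by morphisms $F\to F_\theta[k]$. By \eqref{E:hom}, the elements of $T_V$ give morphisms $F\to V*F_\theta[k]$. The next statement is a counterpart for $\BunP$ of the Hecke property proved in \cite{BG}.

\begin{Cor}\label{C:hecke}
The right $\CW$-module $T_V$ has a homogeneous basis which induces an isomorphism $\bigoplus_\theta V_\theta\otimes F_\theta\to V*F$.
\end{Cor}

\begin{proof}
Consider the $\on{End}(V)$-valued functions $g$ and $g^{-1}$ on $\cG\times\CS$. Lift them, equivariantly and homogeneously, to matrices $u$ and $u'$ over $\bW$. By Nakayama's lemma the columns of $u$ form a basis of $T_V$. The morphisms $\rho(u)$ and $\rho(u')$ are mutually inverse modulo $\hbar$, hence also after forgetting the equivariance. The forgetful functor is conservative, so $\rho(u)$ is an isomorphism.
\end{proof}

Transporting $\rho$ by $z\mapsto z^{-1}$, we get a homomorphism $\rho^\infty$ built from modifications at $\infty$. Both $\rho$ and $\rho^\infty$ take values in the analog of $\bR$ for modifications at the two points $0$ and $\infty$.

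\begin{Cor}\label{C:comm}
The images of $\rho$ and $\rho^\infty$ commute.
\end{Cor}

\begin{proof}
It is enough to check this on generators. By Lemma \ref{L:prod} for $x=\infty$ and its mirror image, the two products of $b_\xi$ and $b^\infty_{\xi'}$ have the same functional $\eps$. They are equal by the two-point version of Proposition \ref{P:min}. The morphism $\mu$ at either point is a natural transformation of Hecke functors, and the Hecke actions at distinct points commute. So it commutes with all morphisms at the other point.
\end{proof}

\section{Quasimaps' spaces: proof of the main theorem}\label{S:proof}

\subsection{Cohomology}
For a complex $K$ on $\CY$, let $\Phi(K)$ be its equivariant cohomology on the locus where the $G$-bundle is trivial, summed over the components. The functor $\Phi$ turns $t_\theta$ into a shift of the bigrading, and $\Phi(F)=\CH$. The stack $G\backslash\CQ^\theta_\lambda$ is open in the Hecke correspondence over $\BunP$, which is a fibration with a Schubert variety as its fiber. Hence $\Phi(V_\lambda*F)=\CH_\lambda$.

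An element $w\in\CW$ acts on $\CH_\lambda$ through $V_\lambda*\rho(w)$. The homomorphism $\rho^\infty$ gives a second, commuting action, which on $\CH$ is $w\mapsto\iota w\iota$. By \ref{SS:sat}(b), the center $Z$ acts on $\CH$ as the ring of equivariant parameters.

Since $\CQ^\theta$ is projective, its equivariant intersection cohomology is free over $Z$, and the Poincar\'e pairing on it is perfect. So $\CH^\vee$ is $\CH$ with the \emph{transposed} right action of $\CW$. This action is induced by the Verdier duals of the morphisms $\rho(w)$, which again lie in $\bR^{\cG}$.

Let $\CH^{\le k}$ be the compactly supported equivariant intersection cohomology of the open subsets of the $\CQ^\theta$ where the defect at $\infty$ has height at most $k$. The maps $t_\theta$ do not change the defect at $\infty$. Hence $\bR^{\cG}$ acts on all the $\CH^{\le k}$, compatibly with the maps between them.

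\begin{Lem}\label{L:flag}
The spaces $\CH^{\le k}$ form a Verma flag of $\CH$, both for the left action and for the transposed action. For the left action $\CH^{\le0}\simeq M$. Moreover, $\ch\CH=\ch\BS$.
\end{Lem}

\begin{proof}
Let $j$ be the inclusion of the locus in $\CQ^\theta$ where the defect at $\infty$ equals $\gamma$. This locus is $G\times_P\QM^{\theta-\gamma}$. The group $\CC^*$ contracts it onto the copy of $G/P$ formed by the constant maps with defect $(\theta-\gamma)\cdot0+\gamma\cdot\infty$. Let $i$ be the inclusion of this copy. By the contraction principle, the compactly supported equivariant cohomology of $j^*F$ is $H^*_{G\times\CC^*}(G/P,i^!j^*F)$.

To compute the stalks of $i^!j^*F$, use $1\in\PP^1$ as the base point. By the factorization property of based quasi-maps \cite[Section 2]{BFG}, near our copy of $G/P$ the variety $\CQ^\theta$ is \'etale locally isomorphic to $G/P\times\QM^{\theta-\gamma}\times\QM^\gamma$, compatibly with the defects. So a stalk of $i^!j^*F$ is the tensor product of two spaces: the costalk of the intersection complex of $\QM^{\theta-\gamma}$ and the stalk of that of $\QM^\gamma$. Both are taken at a quasi-map whose whole degree is a defect at one point. By \eqref{E:stalk} and duality, the Poincar\'e polynomial of this product is
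$$
t^{\ell(\theta)}P_{\theta-\gamma}(t)P_\gamma(t^{-1}).
$$
All degrees are even. Therefore $H^*_{G\times\CC^*}(G/P,i^!j^*F)$ is free over $H^*_{L\times\CC^*}(pt)$ with this graded rank, and the long exact sequences break into short ones. Thus the $\CH^{\le k}$ filter $\CH$, the successive quotients are free over $Z$, and
$$
\ch\bigl(\CH^{\le k}/\CH^{\le k-1}\bigr)=\ch M\cdot\sum_{|\gamma|=k}P_\gamma(t^{-1})q^\gamma .
$$
Now apply Lemma \ref{L:verma} to both actions, and compare with \eqref{E:chS}.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}
Part (4) is contained in Lemma \ref{L:flag}. The same lemma and Proposition \ref{P:rec} give the isomorphism in (1). Its uniqueness follows from Proposition \ref{P:S}(3).

By Corollary \ref{C:comm} and Proposition \ref{P:S}(3), the operator $\iota w\iota$ is right multiplication by a unique element $\tau(w)$. The map $\tau$ is a bigraded anti-homomorphism with $\tau(\hbar)=-\hbar$. Modulo $\hbar$ the involution $\iota$ is trivial, and the left and right actions of $\CC[\CS]$ on $\BS/\hbar\BS$ are equal and faithful. So $\tau\equiv\on{id}\bmod\hbar$, and $\tau$ is bijective. This proves (2).

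Applying $\Phi$ to the morphisms given by $T_V$, we get a map $T_V\otimes_\CW\CH\to\Phi(V*F)$. It is bijective by Corollary \ref{C:hecke}. It is left $\CW$-linear by \eqref{E:hom}, and it commutes with the operators at $\infty$ by Corollary \ref{C:comm}. This proves (3). \qed

\subsection{Proof of Corollary \ref{C:main}}
Modulo $\hbar$, the bimodule $T_V$ is $V\otimes\CC[\CS]$. The equivariant parameters act on $\CH_\lambda$ through the center at $\infty$, where the bundle is trivialized. Setting them to zero gives the non-equivariant cohomology on one side and imposes the equations of $\CN$ on the other. The functor $H^d_{\CS_-}$ is right exact, because $\CS_-$ is given by $d$ equations. So it commutes with this specialization. \qed

\section{Whittaker vector and Shapovalov form}\label{S:based}

We finish by recovering the relation of \cite{BFFR} from the open part of $\CQ^\theta$. The group $GL(n)$ used there differs from $SL(n)$ by one central variable on each side. Put
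$$
\IH_c=\bigoplus_\theta\IH^*_{c,L\times\CC^*}(\QM^\theta),\qquad \IH=\bigoplus_\theta\IH^*_{L\times\CC^*}(\QM^\theta).
$$
These are cohomology groups of the locus without defect at $\infty$. So $\CW$ acts on them, commuting with $H^*_{L\times\CC^*}(pt)=\CC[\ft]^{W_L}[\hbar]$. The map $\IH_c\to\IH$ is $\CW$-linear and becomes an isomorphism after localization. Let $1^\theta\in\IH$ be the unit classes, with $1^\theta=0$ unless $\theta\geq0$.

\begin{Thm}\label{T:based}
\begin{enumerate}
\item There are isomorphisms of $\CW$-modules $\IH_c\simeq M$ and $\IH\simeq\Hom_A(M',A)$. They are linear over $A=H^*_{L\times\CC^*}(pt)$.
\item We have $Y_j1^\theta=\ev(Y_j)\,1^{\theta-\beta_j}$. Here $\ev(Y_j)\ne0$ exactly when $|\beta_j|=1$ and $Y_j$ is the unique generator of largest degree in its weight. Thus $\sum1^\theta$ is a Whittaker vector for a functional that is regular in the sense of \cite{BFFR}.
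\item There is a $\CC[\hbar]$-linear anti-involution $\varsigma$ of $\CW$ that preserves degrees, reverses weights and is trivial on $A$. Its Shapovalov form is $(-1)^{|\theta|}$ times the Poincar\'e pairing.
\end{enumerate}
\end{Thm}

\begin{proof}
(1) By Lemma \ref{L:flag}, the space $\IH_c=\CH^{\le0}$ is $M$ for the left action and $M'$ for the transposed one. The action in weight zero is an algebra isomorphism $\phi:A\to H^*_{L\times\CC^*}(pt)$. In view of Poincar\'e duality, it remains to show that $\phi$ is the identity. By \ref{SS:sat}(b) and Galois theory, $\phi$ is the pull-back along an element $g\in\pm W_G$ that normalizes $W_L$.

Let $\alpha$ be a simple coroot outside $L$, let $\check\alpha$ be the corresponding root, and let $\theta$ be the class of $\alpha$. A parametrization of the corresponding Schubert line is a smooth point of $\QM^\theta$. It is fixed by the subtorus of $T\times\CC^*$ with Lie algebra $\{\hbar=-\check\alpha(a)\}$. Restriction to this point sends $1^\theta$ to $1$. It kills $\IH_c$, which is the cohomology with support at the $\CC^*$-fixed point. Hence at every point of this hyperplane the specialization of $\IH_c\to\IH$ is degenerate in weight $\theta$. Since $|\theta|=1$, the non-zero vectors in its kernel are singular.

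So \eqref{E:link} holds at $(ga,-\check\alpha(a))$ for all $a\in\ft$. As $\ft$ is irreducible, one $\sigma$ works for all $a$. This means that
$$
\sigma^{-1}\zeta=\zeta-\la\alpha,\zeta\ra\,g\check\alpha\qquad(\zeta\in\fz).
$$
Comparing lengths, we get $\la\alpha,\zeta\ra=\la g\alpha,\zeta\ra$. Therefore $g$ acts trivially on $\Lambda$ and on $\fz$. For a Borel subgroup this says that $g=1$, so no sign occurs in \ref{SS:sat}(b). For general $P$ we may then take $g\in W_G$. Since $g$ fixes $\fz$ pointwise, it lies in $W_L$.

(2) An element $w\in\CW$ of weight $-\gamma$ and degree $n$ acts by a morphism $F\to F_\gamma[n-\ell(\gamma)]$. If $n\le\ell(\gamma)$, the definition of $\eps$ gives
\begin{equation}\label{E:whit}
w\,1^\theta=\eps\rho(w)\,1^{\theta-\gamma}=\ev(w)\,1^{\theta-\gamma},
\end{equation}
and this vanishes if $n<\ell(\gamma)$. By \eqref{E:dj} we have $d_j\le\ell(\beta_j)$. Equality holds only when $Y_j$ lifts a negative simple root vector, and each such vector outside $\cl$ commutes with $e$. For these $j$ we have $\ev(Y_j)\neq0$, since otherwise $1^{\beta_j}$ would be a singular vector of non-zero weight in the localization of $M$.

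(3) We show that Verdier duality preserves $\rho(\CW)$. By Theorem \ref{T:pres} and \ref{SS:sat}(b), this algebra is spanned by the compositions $b_\xi\circ(\varphi*F)$, where $V=V_\lambda$ is irreducible and $\varphi\in\Ext^*(\mathbf 1,\IC_V)$.

Let $p_1,p_2$ be the two projections of the Hecke correspondence to $\CY$, and let $\omega$ be its dualizing complex. Up to shifts, a morphism $V*F\to F_\theta$ is the same as a pairing
$$
\IC_V\otimes p_1^*F_\theta\otimes p_2^*F\to\omega .
$$
Exchange the two projections and translate by $-\theta$. This turns $b_\xi$ into a morphism $b':V^**F\to F_{-\theta}$ of the lowest possible degree, and it turns $\varphi$ into some $\varphi'\in\Ext^*(\mathbf 1,\IC_{V^*})$. The Verdier dual of $b_\xi\circ(\varphi*F)$ is $b'\circ(\varphi'*F)$. So it is enough to see that $\eps(b')$ is the same on all components of $\CY$.

Restrict the pairing to the open set $C$ where the relative position is exactly $\lambda$ and the two projections lie in $t_\theta\Bun_P$ and $\Bun_P$. The fibers of $p_1|_C$ are $\Gr^\lambda\cap\Sigma_\theta$. By \cite{MV}, their components of dimension $\frac12(\dim\Gr^\lambda+\ell(\theta)+m)$ give a basis of $V_\theta(m)^*$, and there are no larger components. So the restricted pairing is a combination of fundamental classes of components of $C$, whose coefficients are the coordinates of $\xi$.

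Over any component of $\Bun_P$, the components of $C$ correspond to those of the degree $\theta$ part of $P((z))\cap G[[z]]z^\lambda G[[z]]$. The exchange of the projections acts on them by inversion. This description does not involve the component of $\Bun_P$, as required.

The map $\rho$ is injective on $\CW$, since $\BS$ is faithful. So transposition defines an anti-involution of $\CW$ that preserves degrees and reverses weights. It is trivial on $A$, which acts in weight zero by multiplication. Multiplying it by $(-1)^{|\theta|}$ in weight $\theta$ gives $\varsigma$.
\end{proof}

\begin{Rem}
We have not compared $\varsigma$ with the explicit anti-involution used in \cite{BFFR}. The norm of the Whittaker vector does not depend on this comparison. Indeed, take any anti-involution $\varsigma'$ that preserves degrees, reverses weights and is trivial on $A$. By \eqref{E:whit}, its Shapovalov form pairs $\sum1^\theta$ with $X^a\in M$ to give $\prod_j\ev(\varsigma'X_j)^{a_j}$. Only the generators of largest degree in the weights of height one can contribute. Hence the series $\sum_\theta q^\theta\int_{\QM^\theta}1$ is the norm of the Whittaker vector for $\varsigma'$ as well, after a translation of $q$ by an element of $Z(\cL)$.
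\end{Rem}

\end{document}
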